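\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\mathbf{e}}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\xin}{x^{\mathrm{in}}}
\newcommand{\xout}{x^{\mathrm{out}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\title[Undecidable Periodic Directions]{Special Hyperbolic Elements and Undecidable Periodic Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every totally real number field $K$ of degree at least $3$, we construct a translation surface over $K$ for which no algorithm decides whether a slope in $K$ is periodic. In degree at most $2$ such an algorithm always exists. Our surface is glued from copies of a Thurston--Veech surface, slit along an eigendirection of a special hyperbolic element. The main step shows that no algorithm decides whether an interval exchange with lengths in $K$ has finite order.
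\end{abstract}

\maketitle

\section{Introduction}

A {\em translation surface} is a closed surface glued from finitely many plane polygons by translations. It is {\em defined over} a field $K \subset \R$ if the vertices can be taken in $K^2$. A direction is {\em periodic} if every nonsingular trajectory in that direction is closed. The periodic directions of a surface over $K$ lie in $\P^1(K)$, and one would like to know which elements of $\P^1(K)$ occur. For the unfolding of the regular $q$-gon, they correspond to the cusps of the Hecke triangle group $G_q$ \cite{Vee:billiards}, and the problem goes back to Rosen \cite{Ros}.

When $K$ has degree at most $2$, the problem is algorithmically solvable on every surface. Over $\Q$, all rational directions are periodic. Over a quadratic field, a minimal interval exchange has nonzero SAF-invariant \cite{McM:infinite}. An invariant union of intervals with nonzero SAF-invariant is then a finite certificate of non-periodicity, and periodicity always has a finite certificate. Algorithms in this setting go back to Boshernitzan \cite{Bos}. For the Hecke groups with quadratic invariant trace field, the cusps are known explicitly \cite{Leu}, and lengths of closed trajectories are bounded in terms of the height of the slope \cite{McM:heights}.

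In higher degree this certificate can fail to exist. A Veech group may contain {\em special} hyperbolic elements, whose eigenvalues lie in the trace field, and their eigendirections are minimal with vanishing SAF-invariant \cite{AS}. Winsor \cite{Win} found infinitely many orbits of such directions for $G_{18}$, and asked whether any algorithm recognizes the cusps of $G_q$ when the invariant trace field $K_q$ has degree at least $3$. We show that for general translation surfaces there is no such algorithm, and that degree $3$ is the exact threshold.

\begin{thm} \label{thm:surface}
Let $K \subset \R$ be a totally real number field of degree at least $3$. There is a translation surface $X$ defined over $K$ such that every direction in $\P^1(K)$ has vanishing SAF-invariant, and no algorithm decides whether a given element of $\P^1(K)$ is a periodic direction of $X$.
\end{thm}

This applies to every $K_q$ of degree at least $3$, beginning with the field of the heptagon. It implies that on $X$, no computable function of the height of a periodic slope bounds the lengths of its closed trajectories. We deduce Theorem \ref{thm:surface} from a family of interval exchanges that satisfies the alternative in the Veech dichotomy.

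\begin{thm} \label{thm:iet}
Let $K$ be as above, and fix a two-counter machine. There are a permutation, vectors $\ell_0,\ell_1$ over $K$, and a Pisot unit $\rho^{-1} \in K$ with the following property. For every $n \geq 0$, the interval exchange with lengths $\ell_0 - \rho^n \ell_1$ is periodic if the machine halts on input $n$, and is minimal and uniquely ergodic otherwise.
\end{thm}

Some two-counter machines have a non-computable halting set \cite{Min}, so periodicity of interval exchanges over $K$ is undecidable. The group of exchanges of $[0,1)$ with data in the ring of integers of $K$ is finitely generated \cite{Tan} and contains rescaled copies of our maps. It therefore has solvable word problem and unsolvable order problem.

We encode the counters of the machine as exponents of the unit $\rho$, so that each instruction is a $3 \times 3$ matrix. Encodings of this kind are standard for piecewise linear maps \cite{KCG}. The difficulty is to realize prescribed matrices by renormalizations of an interval exchange. We use Penner's construction \cite{Pen}, in which renormalization is a subtraction game on a graph. We first solve the problem with real edge weights, separately in each embedding of $K$, and then merge the solutions into one finite graph by a convexity argument. Related results realize algebraic integers as eigenvalues of graphs \cite{Pan}, \cite{Sal}. Special hyperbolic elements are the building blocks of our graph. They appear again in the passage to a single surface, through words $B^n C B^n$ modeled on the families in \cite{Win}.

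Our surfaces have very large genus and are not lattice surfaces, so the question for $G_q$ remains open. Theorem \ref{thm:surface} shows that a positive answer must use more than the field and the SAF-invariant.

\begin{ques}
Is there a lattice surface whose set of periodic directions is not computable?
\end{ques}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Firing games and counter machines}

We attach interval exchanges to weighted graphs, and then encode counter machines by matrices. Throughout, $K$ is totally real of degree $d \geq 3$, with ring of integers $\mc{O}$. Its embeddings are denoted $\sigma$, and $\sigma = 1$ is the inclusion in $\R$. \\

\paragraph{\bf Interval exchanges from graphs.} Take a finite connected bipartite multigraph with a cyclic order on the edges at each vertex. An edge $e$ has endpoints $a(e)$ and $b(e)$ in the two parts. Let $\alpha e$ and $\beta e$ be the next edges at these endpoints. Given weights $x \geq 0$ on the vertices, define an interval exchange of $\bigsqcup_e \{e\} \times [-x_{b(e)}, x_{a(e)})$ by
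\[
f_x(e,y) = \begin{cases} (\alpha e,\, y - x_{b(\alpha e)}), & y \geq 0, \\ (\beta e,\, y + x_{a(\beta e)}), & y < 0. \end{cases}
\]
To {\em fire} a vertex is to subtract from its weight the weights of its neighbors, with multiplicity. Undoing a firing preserves both nonnegativity and positivity.

\begin{lem} \label{lem:induce}
If firing a vertex takes $x$ to $x' \geq 0$, then $f_{x'}$ is the first return map of $f_x$ to a set meeting every orbit. Suppose an infinite firing sequence keeps all weights positive, and is a concatenation of blocks from a finite list, each firing every vertex. Then $f_x$ is minimal and uniquely ergodic.
\end{lem}

\begin{proof}
By symmetry, suppose the fired vertex $a$ lies in the first part. A point $(e,y)$ with $y < 0$ and $a(\beta e) = a$ goes to $(\beta e, y + x_a)$. It then travels once around $a$, with second coordinate at least $x_a'$, until it reaches $(\beta e, y + x_a')$. All other points of the smaller domain return in one step. A point outside the smaller domain loses $x_a - x_a'$ on each circuit of $a$, so it eventually enters.

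Thus the return path of an interval leading to the fired vertex visits every interval that runs along that vertex, and those intervals lead to all its neighbors. By connectedness, a bounded number of consecutive blocks has a strictly positive visitation matrix. One such matrix recurs infinitely often, which gives minimality and unique ergodicity by the usual criterion \cite{Vee:iet}.
\end{proof}

\paragraph{\bf Symmetric games.} A unit $u > 1$ is {\em Pisot} if $|u^\sigma| < 1$ for all $\sigma \neq 1$. Since $d \geq 3$, it then satisfies $|u^\sigma|^{-1} < u$. The next lemma follows an argument of Pankau \cite{Pan}.

\begin{lem} \label{lem:U}
Let $u_0 \in K$ be a Pisot unit. There is a positive vector $\xi$ over $K$ such that for arbitrarily large powers $u$ of $u_0$, some symmetric unimodular integer matrix $U$ satisfies $U\xi = u\xi$, with all entries of $U$ and $U - U^{-1}$ positive.
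\end{lem}

\begin{proof}
By the four squares theorem, $K$ with its trace form embeds isometrically in $\Q^{4d}$. Extend multiplication by $u_0$ by the identity on the orthogonal complement. After conjugating by a rational orthogonal matrix, we may assume that the eigenvector $\xi$ for $u_0$ is positive. This symmetric rational matrix preserves a lattice, so some power preserves $\Z^{4d}$. The simple eigenvalue $u_0$ strictly dominates the other eigenvalues and all their inverses, so high powers are as required.
\end{proof}

Fix such $u$, $U$, $\xi$, and put $\theta = u^{-2}$. Let $H$ be the disjoint union of a {\em double star}, with two adjacent centers each carrying eight leaves, and three pairs $r_i, r_i'$ ($i = 0,1,2$), each joined by a triple edge.

A {\em symmetric game} is a finite loopless multigraph, with adjacency matrix $\mathsf{A}$, whose vertices are called {\em double} or {\em simple}. Each simple vertex has neighbors, all of them double. In addition, the simple vertices are partitioned into copies of $H$, and we also write $H$ for the adjacency matrix of these copies. We require $\mathsf{A} + H$ to be connected. Firing $v$ replaces $x_v$ by
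\[
\theta\,(x_v - u(\mathsf{A}x)_v) \quad (v \text{ double}), \qquad x_v - u(\mathsf{A}x)_v - (Hx)_v \quad (v \text{ simple}).
\]
Weights are {\em terminal} if they vanish off the double stars, and on each double star they take one value at both centers and one value at all leaves.

\begin{lem} \label{lem:game}
Each symmetric game is simulated by firings on a connected bipartite graph, whose weights $\hat{x}$ are fixed positive $K$-multiples of coordinates of $x$. For weights in any $K$-vector space,
\begin{equation} \label{eq:saf}
\sum_e \hat{x}_{a(e)} \wedge_\Z \hat{x}_{b(e)} = 0 .
\end{equation}
If $x \geq 0$ is terminal, then $f_{\hat{x}}$ is periodic.
\end{lem}

\begin{proof}
Let $\mc{U}$ be block diagonal, with a block $U$ for each double vertex and a block $I$ for each simple vertex. Take the bipartite graph with the nonnegative integer matrix
\[
N = \mc{U} - \mc{U}^{-1} + \mc{U}^{-1}(\mathsf{A} \otimes U + H \otimes I).
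\]
Give the columns the weights $x \otimes \xi$ and the rows the weights $\mc{U}(x \otimes \xi)$. Put $c = u$ if $v$ is double and $c = 1$ if $v$ is simple, and let $x_v'$ be the result of firing $v$. Firing the rows above $v$ changes their weights to $c\,x_v'\xi$. Firing the columns above $v$ then changes their weights to $(c^2 x_v' - (c^2 - 1)x_v')\xi = x_v'\xi$. This is the simulation, and (\ref{eq:saf}) holds because $\mc{U}N$ is symmetric.

For terminal $x$, the support of $\hat{x}$ lies in a disjoint union of double stars. Consider one, with weight $t$ at the centers and $t'$ at the leaves. If $t = 0$, then $f_{\hat{x}}$ permutes intervals. Otherwise every orbit reaches the central edge. From there it goes around one center, where each leaf rotates it by $-t'$ modulo $t$, and then around the other, where each leaf rotates it by $t'$. So it closes up.
\end{proof}

\paragraph{\bf Counter machines.} A two-counter machine is a finite program that increments, decrements, and tests for zero two nonnegative integers. On input $n$ the counters start at $(0,n)$. We may assume that both are emptied before halting.

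Let $\rho \in (0,1)$ be a unit. Write vectors in $K^3$ as $y = (s,y_1,y_2)$, and put $w_0 = (1,0,0)$, $w_1 = (1,1,0)$, $w_2 = (1,0,1)$. We use two kinds of {\em instructions} in $\GL(3,\mc{O})$. A {\em wait} has {\em index} $0$ and multiplies $s$ by $\rho$. For $i \in \{1,2\}$ and $\beta \in \{0,\pm 1\}$, the {\em event} $(i,\beta)$ has index $i$ and acts by
\[
s \mapsto \rho^{40} y_i + \rho^{40+\beta}(s - y_i), \qquad y_i \mapsto y_i - s .
\]
For $n_1,n_2 \geq 40$, let
\[
[n_1,n_2]_1 = (1 - \rho^{n_1+n_2},\, 1,\, \rho^{n_1}), \qquad [n_1,n_2]_2 = (1 - \rho^{n_1+n_2},\, \rho^{n_2},\, 1).
\]
Up to positive scalars, the event $(1,\beta)$ followed by $n_1 - 40$ waits takes $[n_1,n_2]_1$ to $[n_1+\beta,n_2]_2$. The event $(2,\beta)$ followed by $n_2 - 40$ waits takes $[n_1,n_2]_2$ to $[n_1,n_2+\beta]_1$. At each stage, the vector is a positive multiple of one within $O(\rho)$ of some $w_k$.

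We regard $n_1 - 40$ and $n_2 - 40$ as the counters and address them alternately, using $\beta = 0$ for tests and idle turns. The program becomes a finite directed graph. Each event leads to a state from which there is an event, used if the counter just addressed was zero, and a wait. The wait leads to a second state, which has a wait loop and an event. After emptying the counters, the program ends with an event $(2,0)$, leading to a state $p_*$ with no outgoing arrows. The run on input $n$ starts at $[40,40+n]_1$. It is either infinite, or reaches $p_*$ with a positive multiple of $y_* = [40,40]_1$.

Finally, let $z > 0$ be another unit, and multiply each wait by $z$ and each event by $z^{40}$. Put $M = 20(d-1)$. Subdivide each wait into $M$ arrows and each event into $40M$ arrows. The first of these keeps the index of the instruction, and the others get index $0$. The resulting graph $\mc{M}$ has no loops, and the arrows leaving any state have distinct indices. We may factor each instruction into invertible matrices $A_\eta$ along its arrows $\eta$ in any way we like, since two factorizations differ by changes of basis at the new states. When discussing integrality, we put the whole instruction on its last arrow.

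%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Networks}

We want a symmetric game whose weights are linear functions of $y$, and in which a fixed firing sequence carries out each $A_\eta$. In this section, we reduce its construction to a problem with real coefficients. \\

\paragraph{\bf Words.} The vertices of the game will be divided into {\em classes}, and a letter $j$ will mean that all vertices of class $j$ are fired. The simple classes are the vertices of $H$. The double classes are a class $*$, classes $c_{p0}, c_{p1}, c_{p2}$ for each state $p$ of $\mc{M}$, and classes $b_\eta, g_\eta, h_{\eta 1}, h_{\eta 2}, h_{\eta 3}$ for each arrow $\eta$. Two distinct classes are {\em linked} unless both are simple.

Fix a large integer $\nu$, and treat $E_i = (r_i r_i')^\nu$ as a single letter. With no outside weights, $r_i r_i'$ acts by $\Phi = \left(\begin{smallmatrix} 1 & -3 \\ -3 & 10 \end{smallmatrix}\right)$. Let $\Lambda$ be the larger eigenvalue of $\Phi^\nu$. To an arrow $\eta : p \to p'$ of index $i$, assign the word
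\begin{equation} \label{eq:word}
c_{pi} \;\; b_\eta \;\; E_i \;\; h_{\eta 1} \;\; {*} \;\; h_{\eta 2} \;\; \mc{R}_\eta \;\; h_{\eta 3} \;\; \mc{S}_\eta \;\; g_\eta \;\; {*} \;\; h_{\eta 1} \;\; h_{\eta 3} \;\; h_{\eta 2} ,
\end{equation}
read from left to right. Here $\mc{R}_\eta$ lists the classes $h_{\eta' 1}$ with $\eta' \neq \eta$. The {\em sweep} $\mc{S}_\eta$ lists once each class other than $*$, $g_\eta$, the $h_{\eta l}$, and those in $\mc{R}_\eta$. It begins with $b_\eta$, the three $c_{pk}$, and the three $c_{p'k}$, and no two simple classes are consecutive in it. All words have the same number $D$ of letters.

Subdivide each arrow into {\em steps}, one for each letter. Attach at $p_*$ one more step, with letter $c_{p_* 1}$, ending at a {\em final vertex}. Call the resulting graph $\mc{T}$. Each step $t$ of the arrow $\eta$ carries the space $W_t = K^3$ of the state $p$, which $A_\eta$ identifies with the space of $p'$. The final step carries only the line through $y_*$. \\

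\paragraph{\bf Labels.} A {\em label} of a double class $j$ is a choice of linear functional at each vertex of $\mc{T}$ that is unchanged along steps not involving $j$ and is zero at the final vertex. A label of $H$ is a tuple $(\lambda_j)_{j \in H}$ of such choices, with $\lambda_j$ unchanged along steps not involving $j$, that is terminal at the final vertex.

Let $t$ be a step involving $j$, and let $\lambda^\pm$ be the values of a label before and after it. Define $\delta_{tj}\lambda \in W_t^*$ to be the value that $u^{-1}(\mathsf{A}x)_v$ must have for the step to take $\lambda^-$ to $\lambda^+$. For a double letter, a simple letter, and $E_i$ respectively,
\begin{gather*}
\delta_{tj}\lambda = \theta\lambda^- - \lambda^+, \qquad \delta_{tj}\lambda = \theta(\lambda_j^- - \lambda_j^+ - (H\lambda^-)_j), \\
(\delta_{t r_i'}\lambda,\, \delta_{t r_i}\lambda) = -3\theta\,(1 - \Phi^\nu)^{-1}(\lambda^+ - \Phi^\nu\lambda^-),
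\end{gather*}
where the last formula uses the components $(r_i,r_i')$ of $\lambda^\pm$. Let $L_j$ be the lattice of labels $\lambda$ for which $\lambda$ and $\delta\lambda$ are $\mc{O}$-valued. All simple classes share one lattice $L_H$, and the class $j$ reads its own component.

\begin{lem} \label{lem:supply}
Any family of $\mc{O}$-valued functionals on the steps of a class $j$ is a sum of restrictions of labels in lattices $L_{j'}$, with $j'$ linked to $j$. If $j$ is simple, $L_*$ suffices. If $j \neq *$ is double, $L_*$ and $L_H$ suffice.
\end{lem}

\begin{proof}
Deleting the steps of $*$ cuts $\mc{T}$ into trees, and by (\ref{eq:word}) each tree contains at most one step of any class. A label of $*$ can be prescribed freely on each tree except the one containing $p_*$. That tree has no simple steps. On it we use a label of $H$ that equals the desired functional at both centers after their last firings, and is zero otherwise. For $j = *$, use labels of $h_{\eta 1}$ and $h_{\eta 3}$ supported between their two steps in the word of $\eta$.
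\end{proof}

\paragraph{\bf From networks to graphs.} Fix an embedding $\sigma$, and apply it to $\theta$, $y_*$ and the instructions. A {\em network} consists of a Euclidean space $V_j$ for each class, the same one for all simple classes, a $V_j$-valued real label $x_j$ for each class, and bilinear {\em couplings} $F_{jj'} = F_{j'j}^T$ on $V_j \times V_{j'}$ for linked classes. We require that for each step $t$ involving $j$,
\begin{equation} \label{eq:net}
\lr{v, \delta_{tj}x} = \sum_{j'} F_{jj'}(v, x_{j'}(t)) \qquad \text{for all } v \in V_j ,
\end{equation}
as functionals on $W_t$. Let $P_{jj'} : V_{j'} \to V_j$ be the operator representing $F_{jj'}$. The network is {\em complete} if every real label of every class has the form $\lr{v,x_j}$. Given a unit vector $\e_j \in V_j$, a vector is {\em $\eps$-positive} if it is nonzero and makes an angle less than $\eps$ with $\e_j$.

\begin{prop} \label{prop:graph}
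Given $d$ and a bound on dimensions, there is $\eps > 0$ with the following property. Suppose we have a complete network for each $\sigma$. Suppose there are unit vectors $\e_j \in V_j^1$, the same for all simple classes, and numbers $p_{jj'} > 1/(\eps u)$, such that for all linked classes
\[
\|P^1_{jj'} - p_{jj'}\,\e_j\e_{j'}^*\| < \eps\, p_{jj'}, \qquad \|u^\sigma P^\sigma_{jj'}\| < \eps\, u\, p_{jj'} \quad (\sigma \neq 1).
\]
Then there is a symmetric game, divided into classes and carrying $K$-valued labels, in which every step of $\mc{T}$ changes the weights as the labels prescribe. The weights of class $j$ are positive wherever $x_j^1(y)$ is $\eps$-positive.
\end{prop}

\begin{proof}
Put $V_j = \bigoplus_\sigma V_j^\sigma$ and $N_{jj'} = \bigoplus_\sigma u^\sigma P^\sigma_{jj'}$. By completeness, $v \mapsto \lambda_v = \lr{v,x_j}$ maps $V_j$ onto $L_j \otimes \R$. Choose a lattice $\Gamma_j \subset V_j$ mapping onto $L_j$. In an orthonormal basis starting with $\e_j$, consider the box $[a,2a] \times [-\sqrt{3},\sqrt{3}]^{\dim V_j - 1}$, where $a = \sqrt{3/7}$. It contains the ball of radius $0.3$ about $\e_j$, and its uniform measure has second moment matrix $I$. Let $\Omega_j$ be its set of points in $\frac1n\Gamma_j$. For large $n$, multiplying the uniform measure on $\Omega_j$ by $1$ plus a small quadratic form gives weights $\omega_j \geq 1/(2|\Omega_j|)$ with second moment exactly $I$. We make the same choices for all simple classes.

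{\em Claim.} If $s \in \frac1n\Gamma_j$ is long enough and close enough to $\e_j$ in direction, then the function $m_s = \lr{s,\cdot}\,\omega_j$ is a convex combination of multisets in $\Omega_j$ with sum $s$. The constants depend only on the dimension.

If not, some $\varphi : \Omega_j \to \R$ has smaller sum against $m_s$ than against every such multiset. Note that $\sum m_s(v) v = s$. By linear programming duality, after subtracting a linear function we may assume that $\varphi \geq 0$ and that $s$ is a nonnegative combination of at most $\dim V_j$ zeros of $\varphi$. Fix a large even integer $r$, depending on the dimension. Multiply the coefficients of this combination by $1 - r/\|s\|$ and round them down. The remainder is $rs/\|s\| + O(1)$, so it is a sum of $r$ lattice points within $0.1$ of $\e_j$. Pair them up, and perturb each pair by $\pm v$, for a uniformly random lattice vector $v$ of norm at most $0.1$. This gives a multiset with sum $s$ on which $\varphi$ sums to $O(\bar\varphi)$, where $\bar\varphi$ is the average of $\varphi$. The sum against $m_s$ is at least a constant times $\|s\|\bar\varphi$. This contradiction proves the claim.

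Now let $v \in \Omega_j$. By (\ref{eq:net}), the vectors $s_{j'} = N_{j'j}v$ solve
\begin{equation} \label{eq:star}
\sum_{j'} \lambda_{s_{j'}}(t) = u\,\delta_{tj}\lambda_v \qquad \text{for all steps $t$ of $j$.}
\end{equation}
By Lemma \ref{lem:supply}, the solutions of (\ref{eq:star}) in $\bigoplus \frac1n\Gamma_{j'}$ form a nonempty affine lattice spanning the space of real solutions. So $(N_{j'j}v)_{j'}$ is an average of lattice solutions within $O(1/n)$ of it. For small $\eps$, the claim applies to each of their components. We obtain a random family of multisets in the $\Omega_{j'}$ whose sums satisfy (\ref{eq:star}), and in which $v'$ has expected multiplicity $\lr{N_{j'j}v,v'}\,\omega_{j'}(v')$.

Take mass $\omega_j(v)$ of vertices with class $j$ and type $v$, and give them half-edges according to this random family. The mass of half-edges from $(j,v)$ to $(j',v')$ is $\omega_j(v)\lr{N_{j'j}v,v'}\omega_{j'}(v')$, which is symmetric. Each type also has the same mass in all simple classes. These are homogeneous integer linear conditions on finitely many nonnegative masses, so they have a nonzero solution in nonnegative integers. Match the half-edges, group simple vertices of equal type into copies of $H$, and keep one connected component. A vertex of type $v$ gets the label $\lambda_v$, and (\ref{eq:star}) says that the steps act correctly. Finally, for small $\eps$, each $v \in \Omega_j$ has positive inner product with every $\eps$-positive vector.
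\end{proof}

\paragraph{\bf Completing a network.} The {\em residuals} are the differences between the left and right sides of (\ref{eq:net}). A network is {\em regular} if the map from inner products, couplings and labels to residuals is a submersion there. A class $j$ is {\em separated} if the labels give an injective map $\bigoplus_t W_t \to \bigoplus_{j'} V_{j'}$, where $t$ runs over the steps of $j$ and $j'$ over the classes linked to $j$.

\begin{lem} \label{lem:complete}
Suppose a network is regular and $*$ is separated. After enlarging each $V_j$ by the dimension of its space of labels, there are complete networks arbitrarily close to it.
\end{lem}

\begin{proof}
Let $\lambda$ be a label of a separated class $j$. There is a functional $\varphi$ on $\bigoplus V_{j'}$ with $\varphi(x(t)) = \delta_{tj}\lambda$ at all steps of $j$, and it can be chosen to depend smoothly on the labels $x$. Add to $V_j$ an orthogonal vector of squared length $\mu$, with label $\lambda$ and coupling $\mu\varphi$. For a label of $H$, use one functional for each simple class.

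The new equations hold, and the old ones are perturbed smoothly by $O(\mu)$. By regularity, they can be solved again for small $\mu > 0$. The new residuals can be varied freely through $\varphi$, so the enlarged network is regular. In orthonormal coordinates, all new entries are $O(\sqrt{\mu})$.

Add in this way a basis of the labels of $*$. By Lemma \ref{lem:supply}, the simple classes are then separated. Add a basis of the labels of $H$. All remaining classes are then separated, and we treat them in turn.
\end{proof}

\paragraph{\bf Blocks.} The next lemma concerns the equations (\ref{eq:net}) in each word $\eta$, restricted to a subspace $Z_\eta \subset \R^3$. It allows any $\theta \geq 0$.

A {\em skeleton} consists of spaces $V_j$ for some of the classes $c_{pk}$, $b_\eta$ and simple classes, couplings among them, and values $Z_\eta \to V = \bigoplus V_j$ along each word. After the first three letters, these values change only during the sweep, from $\xin$ to $\xout$. Let $\Psi$ be the bilinear form on $V \times Z_\eta$ given by the residuals in the sweep, and put
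\[
\mc{E}_\eta(y) = \Psi(\xout y - \xin y,\, y).
\]
This form is related to the quadratic form that is monotone in Penner's construction \cite{SS}.

Now give each class $h_{\eta l}$ a {\em block}. This is a copy of $Z_\eta$ whose value is the identity between the two steps of $h_{\eta l}$ in the word of $\eta$, and zero at all other times. Let $G_{\eta l}$ be a symmetric form on it, playing the role of the inner product.

\begin{lem} \label{lem:blocks}
Suppose $(y,y') \mapsto \xin y + \xout y'$ is injective for each $\eta$. By choosing the $G_{\eta l}$ and the couplings involving blocks, we can give arbitrary values to the residuals of the skeleton in the sweeps and of the blocks at all their steps. To make these residuals zero, we may take $G_{\eta l} = \mc{E}_\eta/(3+3\theta)$ and couplings of size $O(\max\|\Psi\|)$. The constant depends only on $\mc{M}$ and on bounds for these injections and their left inverses.
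\end{lem}

\begin{proof}
Prescribed residuals only add constant terms to the equations below, so we suppress them. Fix $\eta$. Let $F_l$ couple the skeleton to block $l$, and put $F_l^{\mathrm{in}}(v,y) = F_l(\xin y,v)$, and similarly for $\xout$ and for $\Psi$. Let $F_{kl}$ couple blocks $k$ and $l$, with $F_{13} = 0$. The sweep requires $F_1 + F_2 + F_3 = \Psi$, and the six steps of the blocks require
\begin{align*}
-G_1 &= F_1^{\mathrm{in}}, & -G_2 &= F_2^{\mathrm{in}} + F_{12}^T, & -G_3 &= F_3^{\mathrm{in}} + F_{32}, \\
\theta G_1 &= F_1^{\mathrm{out}} + F_{12}, & \theta G_2 &= F_2^{\mathrm{out}}, & \theta G_3 &= F_3^{\mathrm{out}} + F_{32}.
\end{align*}
Take $G_l = G/3$, and replace the middle column by the sums of the two rows. Their difference is
\[
(1+\theta)G = \Psi^{\mathrm{out}} - \Psi^{\mathrm{in}} + F_{12} - F_{12}^T .
\]
Its symmetric part determines $G$, and its antisymmetric part determines an antisymmetric $F_{12}$. Either row sum then determines $F_{32}$. By injectivity, the outer columns can be solved for $F_1$ and $F_3$. Finally $F_2 = \Psi - F_1 - F_3$.

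It remains to treat the step of each block in a word other than its own. For $\eta' \neq \eta$, let $C_{kl}$ couple block $k$ of $\eta'$ to block $l$ of $\eta$, with $C_{kk} = 0$. These couplings affect none of the equations above. In the word of $\eta$, blocks $1,2,3$ of $\eta'$ receive $C_{12}$, $C_{21} + C_{23}$, $C_{31} + C_{32}$. In the word of $\eta'$, blocks $1,2,3$ of $\eta$ receive the transposes of $C_{21}$, $C_{12} + C_{32}$, $C_{13} + C_{23}$. These six forms can be prescribed freely.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Construction of the networks}

We build a network for $\sigma = 1$, where positivity matters, and then for the other embeddings, where only size matters. We then choose the units and prove Theorem \ref{thm:iet}. \\

\paragraph{\bf The identity embedding.} Here we solve a limiting problem at $\theta = \Lambda^{-1} = 0$ and perturb.

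\begin{prop} \label{prop:first}
For each $\eps > 0$ there is $\kappa > 0$ with the following property. Suppose that $\theta$, $\Lambda^{-1}$, $\|y_* - w_1\|$ and $|\zeta - 5|$ are less than $\kappa$, and that each arrow $\eta$ of index $i$ satisfies
\[
A_\eta w_i = \zeta\,\theta^D\Lambda^{-1}w_0, \qquad \|A_\eta w_k - 5(w_k - w_i)\| < \kappa \quad (k \neq i).
\]
Then there is a regular network for $\sigma = 1$, with $*$ separated and $\dim V_j \leq 3$, such that:
\begin{enumerate}
\item $\|P_{jj'} - p_{jj'}\,\e_j\e_{j'}^*\| < \eps\,p_{jj'}$ for all linked classes, with $p_{jj'} \geq \kappa$.
\item If $A_\eta y$ is within $\kappa$ of some $w_k$, then every $x_j(y)$ is $\eps$-positive at the start of $\eta$. At the final vertex, $x_j(y_*)$ is $\eps$-positive for $j$ in the double star.
\end{enumerate}
\end{prop}

\begin{proof}
At $p_*$, replace the basis vector $w_1$ by $y_*$. Let $Z_\eta$ be the span of the $w_k$ with $k \neq i$. Each $V_j$ will be a line $\R\e_j$, plus an orthogonal block when $j = h_{\eta l}$. Let $\gamma_{pk} \in \bigoplus V_j$ be the value of the labels on $w_k$ at the state $p$. The labels are determined by the $\gamma_{pk}$, together with their values between two steps of one class within a word.

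{\em Reduction.} We solve the equations on $w_i$ backwards along the word. Multiply the inverse of each step by $\theta$, or by $\theta/\Lambda$ for $E_i$. The resulting maps extend smoothly to $\theta = \Lambda^{-1} = 0$. There, the letter $j$ sends a vector $x$ with $x_j = 0$ to $(Px)_j \in V_j$. The letter $E_i$ gives positive combinations of $(Px)_{r_i}$ and $(Px)_{r_i'}$ in both of its classes. Let $\Pi_\eta$ be the product of these maps over the word. The equations on $w_i$ determine the intermediate values on $w_i$, and otherwise say that
\begin{equation} \label{eq:top}
\gamma_{pi} = \zeta\,\Pi_\eta\gamma_{p'0} .
\end{equation}
For the final step, put $c = c_{p_*1}$ and $\gamma_{p_*1} = \e_c + \theta\,\mathbf{1}/(P\mathbf{1})_c$, where $\mathbf{1}$ is the sum of the $\e_j$ over the double star. It remains to solve (\ref{eq:top}) and the equations on the $Z_\eta$. This system is smooth in $\theta$, $\Lambda^{-1}$, $\zeta$ and $A_\eta|_{Z_\eta}$, including at $\theta = \Lambda^{-1} = 0$.

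{\em A solution in the limit.} Let $\gamma_{pk} = \e_{c_{pk}}$. Couple the lines of two linked classes by $3$ if both lie in one triple $c_{p0},c_{p1},c_{p2}$, by a large number $R$ if one of them is some $h_{\eta l}$, and by $1$ otherwise. The skeleton consists of the classes $c$ and $b$. Call all other lines {\em idle}, and give them the value zero on every $Z_\eta$.

Write $y = \sum_{k \neq i} t_k w_k \in Z_\eta$, and put $\bar{t} = \sum t_k$. At the start, $c_{pk}$ has value $t_k$. The first two letters give $c_{pi}$ the value $-3\bar{t}$ and $b_\eta$ the value $2\bar{t}$. This is $\xin y$. The vector $\xout y$ has value $5t_k$ at $c_{p'k}$ and $-5\bar{t}$ at $c_{p'i}$. Both have coordinate sum zero, and idle lines fire only when the skeleton has one of these two values. So the equations of the idle lines hold. With $Q(x) = \frac12\lr{x,Px}$, summing over the sweep gives
\[
\mc{E}_\eta(y) = Q(\xin y) - Q(\xout y) - \|\xout y\|^2 = 11\sum t_k^2 + \bar{t}^{\,2} .
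\]
This is positive definite, and $p \neq p'$. So Lemma \ref{lem:blocks} solves the remaining equations on the $Z_\eta$, with inner products and couplings on the blocks that do not depend on $R$.

Fix $R$ so large that (1) holds, and that the partial products of $\Pi_\eta$ take each $\e_{c_{p'k}}$ to $\eps$-positive vectors. Then $\Pi_\eta\gamma_{p'0}$ is a positive multiple of $\e_{c_{pi}}$. It is proportional to the coupling of $g_\eta$ with $*$, which enters no other such product. Choose this coupling so that (\ref{eq:top}) holds with $\zeta = 5$.

{\em The system is a submersion at this solution.} We adjust the residuals in five stages. To first order, no stage disturbs an earlier one.

(a) In the limit, $\Pi_\eta$ has image in $V_{c_{pi}}$. Varying $\gamma_{pi}$ therefore adjusts all other components of (\ref{eq:top}).

(b) The values of $c_{pi}$ and $b_\eta$ after the first two letters adjust the equations of those letters.

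(c) Lemma \ref{lem:blocks} adjusts the equations of the blocks, and of the skeleton in the sweeps.

(d) An idle line has value zero, so its couplings affect no equations on the $Z_\eta$ except its own. They adjust those equations freely, because the values of the skeleton and of the blocks of other classes at its steps are jointly injective. Indeed, the two steps of $*$ in a word are detected by blocks $3$ and $1$ of that word. Any other step in $\mc{R}_\eta$, $\mc{S}_\eta$ or $g_\eta$ is detected by block $1$ of $\eta$. This leaves the steps $E_i$, which for fixed $i$ are detected by triples $c_p$ with distinct $p$, and the two steps of $h_{\eta l}$ in its own word, which are detected by $\xin$ and $\xout$.

(e) The coupling of $g_\eta$ with $*$ adjusts the last component of (\ref{eq:top}).

The implicit function theorem now gives a regular network when $\kappa$ is small. Properties (1) and (2) follow by continuity. For (2), note that the value of a class at the start of a word is its value just before its first step, which after rescaling tends to a partial product of $\Pi_\eta$.

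At the two steps of $*$ in the word of $\eta$, the rescaled values on $w_i$ tend to $\eps$-positive vectors in $V_{h_{\eta 2}}$ and $V_{h_{\eta 1}}$. The limiting values on the $Z_\eta$ have no idle components, and are jointly injective by (d). So $*$ is separated.
\end{proof}

\paragraph{\bf The other embeddings.} Here the letters $E_0$ supply all the large expansion and contraction, so the couplings stay small.

\begin{prop} \label{prop:conj}
For each $C$ there are $\kappa, C' > 0$ with the following property. Let $\sigma \neq 1$, and give each of the three coordinates a sign $\pm$. Suppose that in suitable bases
\[
A_\eta^\sigma = B_\eta \diag(\Lambda^{n_1},\Lambda^{n_2},\Lambda^{n_3}).
\]
Here each $n_k = n_k(\eta)$ is $0$ or the sign of its coordinate, and is $0$ on the first arrow of an instruction. The matrix $B_\eta$ is within $\kappa$ of a diagonal matrix whose entries satisfy $5 \leq b_k^{\pm 1} \leq C$, according to the signs. Then there is a regular network for $\sigma$ with $*$ separated, dimensions bounded in terms of $\mc{M}$, and $\|P_{jj'}\| \leq C'\theta^\sigma$.
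\end{prop}

\begin{proof}
The skeleton consists of the simple classes. Their common space has an orthonormal basis indexed by pairs $(p,k)$ of a state and a coordinate. The label of $(p,k)$ is nonzero only between the sweeps entering $p$ and the sweeps leaving $p$. At $p$ it equals the $k$th coordinate times a vector $X \in \R^H$. After the next letter $E_i$, it equals the $k$th coordinate times $\Lambda^{n_k}X'$. We take $n_k = 0$ at $p_*$, and choose $X$ and $X'$ as follows.
\begin{itemize}
\item If $n_k = 0$, then $X = X'$ is $1$ at the centers and $\mp\frac12$ at the leaves, for the sign $\pm$.
\item If $n_k = 1$, then $X = (1,-1)$ on $(r_0,r_0')$, and $X' = \Lambda^{-1}\Phi^\nu X$.
\item If $n_k = -1$, then $X' = (1,1)$ on $(r_0,r_0')$, and $X = \Lambda^{-1}\Phi^{-\nu}X'$.
\end{itemize}
The equations at the letters $E_i$ hold, and the labels are terminal at the final vertex.

Put $Q(X) = \frac12\lr{X,HX}$. For the sign $+$ we have $Q(X) + \|X\|^2 = -1$, and for the sign $-$ we have $Q(X') - \|X'\|^2 \geq 1$. All these vectors satisfy $|Q| + \|\cdot\|^2 \leq 15$. Let $Z_\eta = \R^3$, with coordinates rescaled by the $\Lambda^{n_k}$. Summing over the sweep gives
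\[
\mc{E}_\eta(y)/\theta^\sigma = \left(Q(\xin y) - \|\xin y\|^2\right) - \left(Q(\xout y) + \|\xout y\|^2\right).
\]
When $B_\eta$ is diagonal, this form is diagonal. Its coefficients are at least $25 - 15$ for the sign $+$, and at least $1 - 15/25$ for the sign $-$. So it is uniformly positive definite for small $\kappa$.

Since $\theta^\sigma > 1$ and $\Psi = O(\theta^\sigma)$, Lemma \ref{lem:blocks} gives inner products comparable to $1$ on the blocks and couplings of size $O(\theta^\sigma)$. All other classes get $V_j = 0$. The residuals at $E_i$ can be adjusted through the labels just after that letter, and the rest by Lemma \ref{lem:blocks}. So the network is regular. Blocks $1$ and $3$ separate $*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iet}]
After Lemma \ref{lem:complete}, the networks above have dimensions bounded in terms of $\mc{M}$. Let $\eps$ be given by Proposition \ref{prop:graph}, and let $\kappa'$ be small compared with the $\kappa$ of Proposition \ref{prop:first}. Since $d \geq 3$, there are integers $a_\sigma \in \{\pm 1,\pm 2\}$, for $\sigma \neq 1$, with sum zero.

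The logarithms of the totally positive units form a lattice of rank at least $2$ in the trace zero hyperplane, and its first coordinates are dense in $\R$. So there is $C_0$ such that for every $\Lambda_1 > 1$, some totally positive units $\rho,z$ satisfy
\begin{align*}
|\log\rho + \tfrac32 M\log\Lambda_1| &< \kappa', & |\log\rho^\sigma - 30\log\Lambda_1| &< C_0, \\
|\log z - M\log 5| &< \kappa', & |\log z^\sigma - a_\sigma\log\Lambda_1| &< C_0 \qquad (\sigma \neq 1).
\end{align*}
Fix a large constant $C_1$, and let $u \to \infty$ through the powers given by Lemma \ref{lem:U}. Put $\Lambda_1 = (\Lambda\theta^{-D})^{2/3}$, and choose $\nu$ so that $C_1 \leq \Lambda_1/\Lambda \leq 3C_1$. This is possible because $\|\Phi\| < 27$. For large $u$, the unit $\rho^{-1}$ is Pisot.

For $\sigma = 1$, factor the instructions as follows. Each arrow multiplies $s$ by $\rho^{1/M}$ and then the whole vector by $z^{1/M}$. In an event, the first arrow begins by replacing $y_i$ with $y_i - s$, and the last arrow ends by adding $(\rho^{40} - \rho^{40+\beta})y_i$ to $s$. For large $u$, Proposition \ref{prop:first} applies.

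For $\sigma \neq 1$, we drop the superscripts and use the coordinates $s$ and $\tilde{y}_i = \rho^2y_i$. Apart from the scalar $z^{40}$, an event becomes
\[
s' = \rho^{40+\beta}\left(s + (\rho^{-\beta} - 1)\rho^{-2}\tilde{y}_i\right), \qquad \tilde{y}_i' = \rho^{-\beta}\tilde{y}_i - \rho^{-38-\beta}s' .
\]
So every instruction is a diagonal matrix multiplied on both sides by $I + o(1)$. Its diagonal entries are $z^m\rho^{m+\beta}$, $z^m\rho^{-\beta}$ and $z^m$, where $m = 40$ for an event, and $m = 1$, $\beta = 0$ for a wait. Each entry equals $\Lambda_1^a e^{O(C_0)}$ for an integer $a$ with $0 < |a| < 40m \leq mM$. This integer is positive for the coordinate $s$, and has the sign of $a_\sigma$ for the other two.

Distribute $\Lambda^a$ over $|a|$ of the $mM$ arrows, avoiding the first. Spread the remaining factor $(\Lambda_1/\Lambda)^a e^{O(C_0)}$ evenly over all of them. If $C_1$ is large, then Proposition \ref{prop:conj} applies for large $u$, with $C$ independent of $u$. It gives
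\[
\|u^\sigma P^\sigma_{jj'}\| \leq C'|u^\sigma|^{-1} = o(u).
\]

Fix a large $u$, and complete all the networks by Lemma \ref{lem:complete}. Proposition \ref{prop:graph} and Lemma \ref{lem:game} then give a bipartite graph. Evaluating its labels at the initial state on
\[
[40,40+n]_1 = (1,1,\rho^{40}) - \rho^{80+n}w_0
\]
gives lengths of the form $\ell_0 - \rho^n\ell_1$, and the run of the machine gives a firing sequence. By Proposition \ref{prop:first}(2), the weights are positive at the start of the last arrow of every instruction, and hence at all earlier times. If the run is infinite, Lemma \ref{lem:induce} shows that the exchange is minimal and uniquely ergodic. If it halts, the final step produces nonnegative terminal weights, and the exchange is periodic by Lemmas \ref{lem:induce} and \ref{lem:game}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Periodic directions on a single surface}

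We now realize the exchanges of Theorem \ref{thm:iet} as return maps in different directions on one surface. Take a machine with non-computable halting set. Apply Lemma \ref{lem:U} to $\rho^{-1}$, obtaining $U$, $\xi$, and a large eigenvalue $\mu = \rho^{-c}$. For some residue $r$, halting is undecidable on the inputs $4cn + r$. \\

\paragraph{\bf Swaps.} Order $\Gamma = K \oplus K\tau$ so that $\tau$ is a positive infinitesimal, and consider interval exchanges of the line with bounded support and data in $\Gamma$. An identity among them depends on finitely many inequalities, so it stays true when $\tau$ is replaced by a small positive real number. Let $f_\tau$ be the exchange with lengths $\ell_0 - \tau\rho^r\ell_1$, extended by the identity. A {\em swap} interchanges two disjoint intervals of equal length. The next lemma repeats the classical computation of the kernel of the SAF-invariant, see \cite{Vor}.

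\begin{lem} \label{lem:swaps}
The exchange $f_\tau$ is a product of swaps.
\end{lem}

\begin{proof}
Swaps generate a normal subgroup. Every exchange is conjugate by a swap to each of its distant translates, so the quotient is abelian and translations act trivially on it. Let $[a,b]$ be the class of the map interchanging adjacent intervals of lengths $a$ and $b$. It is additive in each variable, and $[a,a] = 0$. So it extends to a homomorphism on $\Gamma \wedge \Gamma$. By definition, $f_x$ is a permutation of intervals of equal lengths, followed by one such interchange for each edge. Its class is therefore $\sum_e [x_{b(e)},x_{a(e)}]$, which vanishes by (\ref{eq:saf}).
\end{proof}

\paragraph{\bf Slit surfaces.} Let $Y$ be the Thurston--Veech surface \cite{Thu} with intersection matrix $U - U^{-1}$. It is tiled by rectangles whose sides are coordinates of $\xi$, and we mark their corners. With $\lambda = \mu - \mu^{-1}$, the horizontal and vertical multitwists are affine maps with derivatives
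\[
T = \left(\begin{matrix} 1 & \lambda \\ 0 & 1 \end{matrix}\right), \qquad C = \left(\begin{matrix} 1 & 0 \\ \lambda & 1 \end{matrix}\right).
\]
The product $B = TC$ is a special hyperbolic element. It has eigenvalues $\mu^{\pm 2}$, with eigenvectors $v_+ = (\mu,1)$ and $v_- = (1,-\mu)$. It maps the quadrant at the lower left corner of each rectangle into itself, so it fixes every separatrix in these directions. We have $Cv_- = a_+v_+ + a_-v_-$ with $a_\pm \in K$ positive. Thus $\phi_n = B^nCB^n$ satisfies
\[
\phi_n v_- = a_+v_+ + \tau a_-v_-, \qquad \tau = \mu^{-4n} = \rho^{4cn}.
\]
The horizontal component of this vector is $s = a_+\mu + a_-\tau$, and $\Gamma = K \oplus Ks$.

Consider the separatrix in direction $v_+$ from the lower left corner of a rectangle. An adjacent sector contains a ray in direction $Cv_-$, whose preimage under $C$ is a separatrix in direction $v_-$. Its images under $\phi_n$ converge to the given separatrix. A {\em slit} is an initial segment of this $v_-$-separatrix, with vector in $Kv_-$. We measure a slit by the horizontal length of its image under $\phi_n$, which lies in $Ks$. Let $\vartheta_n \in \P^1(K)$ be the direction that $\phi_n$ makes vertical. It is a periodic direction of $Y$.

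Choose two horizontally adjacent rectangles lying in different vertical cylinders. Given $w \in K_{>0}$, rescale $Y$ so that the left cylinder has width $w$, and let $w'$ be the width of the right one. Take the two corresponding slits, with lengths $l,l' \in Ks$ that satisfy $0 < l - w < l' < w'$ at $\tau = 0$. Since $\mu$ is large, for large $n$ the image of the first slit crosses the left rectangle and enters the right one. So the first return map to the slits in direction $\vartheta_n$ swaps $[w,l)$ in the first slit with $[0,l-w)$ in the second, and fixes everything else. A single slit shorter than $w$ has the identity as its return map.

Accordingly, call the swap of $[p+w,p+l)$ with $[p',p'+l-w)$ {\em basic} if $w,l,l'$ are as above, $p,p' \in Ks$, and the intervals $[p,p+l)$ and $[p',p'+l')$ are disjoint. Call a swap {\em constant} if its data lie in $Ks$.

\begin{lem} \label{lem:basic}
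Every swap is a product of basic swaps and constant swaps.
\end{lem}

\begin{proof}
Let $\mc{G}$ be the group they generate. The $\gamma \in \Gamma$ for which every bounded interval is translated by $\gamma$ by some element of $\mc{G}$ form a subgroup, which contains $Ks$. Two basic swaps that differ only in $l$ multiply to a swap with translation $p' - p - w$ and length in $Ks$. Juxtaposing these, with $p' - p$ large, and composing with a translation from $Ks$, we see that the subgroup contains $w$. So it is all of $\Gamma$.

Call a length {\em good} if all swaps of that length lie in $\mc{G}$. For this it suffices that $\mc{G}$ swap one fixed interval of that length with arbitrarily distant intervals. Indeed, conjugation then moves the fixed interval to any two given positions while fixing the distant one, and the two resulting swaps generate the desired swap. So the positive elements of $Ks$ and the numbers $l - w$ are good. Sums and positive differences of good lengths are good, so all positive elements of $\Gamma$ are good.
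\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
By Lemmas \ref{lem:swaps} and \ref{lem:basic}, we have $f_\tau = h_m \circ \dots \circ h_1$ with each $h_k$ basic or constant. Let $I$ be an interval with endpoints in $Ks$ that contains all the intervals involved, and let $I_0,\dots,I_m$ be copies of it. We tile each $I_k$ by slits in separate rescaled copies of $Y$. If $h_k$ is basic, we use the two slits that produce it. Everywhere else we use single slits with identity return map, and only one for $I_0$.

Cut along all slits. Glue the incoming side of $I_k$ to the outgoing side of $I_{k+1}$, with indices modulo $m+1$. The gluing map is $h_k$ if $h_k$ is constant, and the identity otherwise. All gluing data lie in $Ks$, so they correspond to fixed multiples of $v_-$ and do not depend on $n$. We obtain a connected translation surface $X$ defined over $K$.

For large $n$, every nonsingular trajectory in direction $\vartheta_n$ either misses the slits and is closed, or meets $I_0$. The first return map to $I_0$ is $f_\tau$, with $\tau = \rho^{4cn}$. So $\vartheta_n$ is periodic exactly when the machine halts on input $4cn + r$, which is undecidable.

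Finally, $Y$ has three periodic directions in $\P^1(K)$ and trace field $\Q(\lambda^2) = K$. So its SAF-invariant vanishes on all of $\P^1(K)$ \cite{CS}. In a direction transverse to the slits, regluing composes a first return map with a product of swaps, which does not change the SAF-invariant. In the direction of the slits, it changes only singular leaves. So the SAF-invariant of $X$ also vanishes on $\P^1(K)$.
\end{proof}

\end{document}
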